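\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\N}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\allowdisplaybreaks

\begin{document}

\title[Burgers limit of the 1D Boltzmann equation]{Hydrodynamic limit of the 1D Boltzmann equation through shock formation in the weakly nonlinear regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a hydrodynamic limit of the Boltzmann equation that holds for general initial profiles and continues through the formation and interaction of shocks. We consider planar flows of hard spheres, cutoff hard potentials or Maxwellian molecules, with Mach number $\eps$ and Knudsen number $\kappa$ satisfying $\eps^2\ll\kappa\ll\eps$. On the time scale $1/\eps$, the two sound waves converge strongly in $L^2$ to entropy solutions of the inviscid Burgers equation. The limiting profile may be any bounded integrable function, and the microscopic part of the data need not be small. The limit follows from a comparison with viscous Burgers waves that is uniform in time and in the Reynolds number. A cancellation between characteristic families reduces the Boltzmann equation to scalar equations whose errors are small relative to the dissipation. Scalar entropy estimates then control these errors across shocks.
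\end{abstract}

\maketitle

\section{Introduction}

\subsection{The model}
We study planar solutions of the Boltzmann equation with Knudsen number $\kappa\in(0,1]$,
\begin{equation}\label{BE}
\pa_tF+\xi_1\pa_xF=\frac1\kappa Q(F,F),\qquad (t,x,\xi)\in\R^+\times\R\times\R^3 .
\end{equation}
The collision operator is
\[
Q(F,G)=\frac12\int_{\R^3\times S^2}|\xi-\xi_*|^\gamma q(\vartheta)\,
\{F'G_*'+G'F_*'-FG_*-GF_*\}\,d\xi_*d\sigma .
\]
Here $\xi'=\xi-[(\xi-\xi_*)\cdot\sigma]\sigma$, $\xi_*'=\xi+\xi_*-\xi'$, and $\vartheta$ is the angle between $\sigma$ and the line through $\xi-\xi_*$. We assume $0\le\gamma\le1$ and Grad's cutoff $0<q(\vartheta)\le C|\cos\vartheta|$. Hard spheres are included.

Let $\M=(2\pi)^{-3/2}e^{-|\xi|^2/2}$, and let $\eps>0$ be the Mach number. Writing $F=\M+\eps\sqrt\M\,g$, we obtain
\begin{equation}\label{g-eq}
\pa_tg+\xi_1\pa_xg=\frac1\kappa\big(Lg+\eps\Gamma(g,g)\big),\qquad g|_{t=0}=g_0,
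\end{equation}
where $\Gamma(g,h)=\M^{-1/2}Q(\sqrt\M g,\sqrt\M h)$ and $Lg=2\Gamma(\sqrt\M,g)$.

The kernel of $L$ is spanned by $\chi_0=\sqrt\M$, $\chi_j=\xi_j\sqrt\M$ for $j=1,2,3$, and $\chi_4=(|\xi|^2-3)\sqrt{\M/6}$. Let $\PP_0$ be the orthogonal projection onto it and $\PP_1=I-\PP_0$. The operator $\PP_0\xi_1\PP_0$ has the orthonormal eigenvectors
\begin{equation}\label{basis}
E_{1,3}=\sqrt{\tfrac3{10}}\chi_0\mp\sqrt{\tfrac12}\chi_1+\sqrt{\tfrac15}\chi_4,\qquad
E_2=-\sqrt{\tfrac25}\chi_0+\sqrt{\tfrac35}\chi_4,\qquad E_4=\chi_2,\qquad E_5=\chi_3,
\end{equation}
with eigenvalues $\la_{1,3}=\mp\sqrt{5/3}$ and $\la_2=\la_4=\la_5=0$. Thus $E_1,E_3$ are the sound modes, $E_2$ is the entropy mode, and $E_4,E_5$ are the shear modes.

\subsection{Notations}
For functions of $\xi$, we write $\ip\cdot\cdot$ and $|\cdot|$ for the inner product and norm of $L^2(\R^3)$. We set $|g|_\nu=|\nu^{1/2}g|$, where $\nu(\xi)\simeq(1+|\xi|)^\gamma$ is the collision frequency. The norms $\|\cdot\|$ and $\|\cdot\|_\nu$ include an $L^2$ integration in $x$, and $H^k$ means $H^k_xL^2_\xi$. The spaces $L^p_{t,x}$ are taken over $\R^+\times\R$. Constants in $\lesssim$, and the small constants $c>0$, never depend on $\eps$, $\kappa$ or time.

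We put $\varphi_i=\PP_1\xi_1E_i$ and $\psi_i=L^{-1}\varphi_i\in\operatorname{Ran}\PP_1$, and define
\begin{equation}\label{coeff}
A_{ij}=-\ip{\psi_i}{\varphi_j},\qquad A_i=A_{ii},\qquad
B_i^{kl}=\ip{\psi_i}{\Gamma(E_k,E_l)},\qquad \beta_i=-B_i^{ii}.
\end{equation}
Lemma~\ref{lem-flux} shows that $A_i>0$, that $\beta_3=-\beta_1=\sqrt2/3$, and that the other $\beta_i$ vanish. We abbreviate $\Lambda=\operatorname{diag}(\la_i)$ and $B_i(a,a)=\sum B_i^{kl}a_ka_l$. Finally, $\ip\varphi h$ is the vector with entries $\ip{\varphi_i}h$.

\subsection{Review of previous works}
The compressible Euler limit of \eqref{BE} is classical as long as the Euler solution is smooth \cite{Nishida,Caflisch}. After shocks appear, the results known to us start from a prescribed wave pattern. Caflisch and Nicolaenko \cite{CN} constructed weak shock profiles. Yu \cite{Yu} approximated a given piecewise smooth flow with weak noninteracting shocks. Huang, Wang, Wang and Yang \cite{HWWY} treated Riemann solutions. Passing to the limit for general data, when shocks form and merge at unknown places, is a long-standing open problem. Vanishing viscosity limits for general small $BV$ data are available for identity viscosity \cite{BB} and for the barotropic Navier--Stokes system \cite{CKV}. Neither argument covers the Boltzmann equation.

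For general data of small Mach number, the acoustic limit identifies the linear propagation of sound on time intervals of order one \cite{BGL,GL,JLM}. For renormalized solutions, Jiang, Levermore and Masmoudi \cite{JLM} reached the range $\eps=O(\sqrt\kappa)$. Guo, Jang and Jiang \cite{GJJ} removed this restriction for smooth solutions constructed by a Hilbert expansion. Shocks play no role in these theorems, since a sound wave needs a time of order $1/\eps$ to break.

On that longer scale, nonlinear acoustics predicts a Burgers equation for each sound wave \cite{Lighthill}, with viscosity proportional to $\kappa/\eps$. DiPerna and Majda \cite{DM} justified the inviscid version from weak solutions of hyperbolic systems; see also \cite{CXZ}. Jiang and Levermore \cite{JL} studied the averaged dissipative systems. To derive shocks from \eqref{BE} in this way, one must let the Reynolds number $\eps/\kappa$ tend to infinity.

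Burgers waves also govern the large-time behavior at fixed viscosity \cite{Kaw87,LZ,LSWX} and at fixed Knudsen number \cite{LY}. The closest work to ours is that of Chang, Wang and Wu \cite{CWW}. They isolate a kinetic Burgers wave in each family and control the coupling between families by a cancellation along characteristics. This gives a pointwise large-time comparison with the Navier--Stokes equations. These theories require the perturbation to be small in $L^1_x$ when length is measured in mean free paths. For \eqref{g-eq} that norm is of order $\eps/\kappa$, so they concern small Reynolds numbers.

Our aim is to carry the cancellation of \cite{CWW} to the opposite regime. To our knowledge, the result is the first hydrodynamic limit of the Boltzmann equation for general profiles beyond the formation of shocks.

\subsection{Main results}
Fix $K\ge1$ and profiles $\bar u_1,\dots,\bar u_5\in L^1(\R)\cap L^\infty(\R)$. We assume that $g_0\in H^2$ and
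\begin{equation}\label{data}
\|g_0\|\le K,\qquad \|\bar u_i\|_{L^1}+\|\bar u_i\|_{L^\infty}\le K .
\end{equation}
The only small parameter is
\begin{equation}\label{omega}
\omega=\frac{\eps}{\sqrt\kappa}+\kappa\|\pa_xg_0\|+\kappa^2\|\pa_x^2g_0\|
+\Big\|\PP_0g_0-\sum_i\bar u_iE_i\Big\| .
\end{equation}
Rates are expressed through the modulus
\[
\Omega(\ell)=\ell+\sum_{i=1,3}\ \sup_{|y|\le\ell}\|\bar u_i(\cdot+y)-\bar u_i\|_{L^1}.
\]
It is increasing and subadditive, and it tends to $0$ with $\ell$. For profiles of bounded variation, $\Omega(\ell)=O(\ell)$.

The first theorem compares $g$ with the solutions $\theta_i$ of
\begin{equation}\label{viscous}
\pa_t\theta_i+\la_i\pa_x\theta_i+\eps\beta_i\pa_x(\theta_i^2)=\kappa A_i\pa_x^2\theta_i,\qquad\theta_i(0)=\bar u_i .
\end{equation}

\begin{theorem}[Approximation at every Reynolds number]\label{thm1}
There are $\omega_0,c,C>0$, depending only on $K$ and the collision kernel, with the following property. If \eqref{data} holds and $\omega\le\omega_0$, then \eqref{g-eq} has a global solution $g\in C([0,\infty);H^2)$. For all $t\ge0$,
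\begin{align}
\Big\|\PP_0g(t)-\sum_{i=1}^5\theta_i(t)E_i\Big\|^2&\le C\,\Omega\big(\min\{\omega(1+\eps t)^{1/2},\ \omega^{1/2}\}\big),\label{main1}\\
\|\PP_1g(t)\|&\le C\big(e^{-ct/\kappa}+\omega\big).\label{main1b}
\end{align}
\end{theorem}

The solution is the one given by Proposition~\ref{prop-energy}, and it is unique in the class described there. The constants do not depend on $\eps/\kappa$, so the viscosity can be removed. Let $u_i$ be the Kruzhkov entropy solution of
\begin{equation}\label{inviscid}
\pa_\tau u_i+\beta_i\pa_y(u_i^2)=0,\qquad u_i(0)=\bar u_i .
\end{equation}
In particular $u_i=\bar u_i$ for $i=2,4,5$.

\begin{theorem}[Hydrodynamic limit with shocks]\label{thm2}
Under the hypotheses of Theorem~\ref{thm1},
\begin{equation}\label{main2}
\sup_{t\ge0}\Big\|\PP_0g(t)-\sum_{i=1,3}u_i(\eps t,\cdot-\la_it)E_i-\sum_{i=2,4,5}\big(e^{\kappa A_it\pa_x^2}\bar u_i\big)E_i\Big\|^2
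\le C\,\Omega\big(\omega^{1/2}+(\kappa/\eps)^{1/4}\big).
\end{equation}
In particular, consider a family of data satisfying \eqref{data}, with fixed $K$ and $\bar u$, for which $\omega\to0$ and $\kappa/\eps\to0$. Then for all $0<\tau_0<\tau_1<\infty$,
\begin{equation}\label{main2b}
\sup_{\tau_0\le\eps t\le\tau_1}\Big\|g(t)-\sum_{i=1}^5u_i(\eps t,\cdot-\la_it)E_i\Big\|\longrightarrow0 .
\end{equation}
\end{theorem}

Every profile $\bar u\in L^1\cap L^\infty$ is admissible whenever $\eps^2\ll\kappa\ll\eps$. Indeed, mollify $\bar u$ at the scale $\kappa$, and let $F(0)$ be the local Maxwellian whose perturbed moments are $\eps$ times this mollification. Then
\[
\omega\lesssim\eps/\sqrt\kappa+\sup_{|y|\le\kappa}\|\bar u(\cdot+y)-\bar u\|\to0 .
\]
For example, if $\bar u\in BV$ and $\kappa=\eps^{3/2}$, the $L^2$ error in \eqref{main2} is $O(\eps^{1/16})$ for all time.

No assumption is made on the number, position or interactions of the shocks. A nonzero sound wave cannot stay smooth, since its $L^2$ norm decays by \eqref{decay}. Hence \eqref{main2b} also shows that the gas loses its acoustic energy in a time of order $1/\eps$, far below the viscous time $1/\kappa$. The limiting loss does not depend on the collision kernel. By \cite{DM,CXZ}, the same Burgers profiles give the leading term of small $BV$ solutions of the compressible Euler equations.

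\begin{remark}
We do not prove the Euler limit at fixed Mach number. The condition $\eps^2\ll\kappa$ is used in Proposition~\ref{prop-energy}, and again to make the bound of Lemma~\ref{lem-bilinear} small relative to the dissipation. We do not claim that it is necessary.
\end{remark}

\subsection{Key ingredients and ideas of the proof}
Measure length and time in mean free paths and mean free times. The perturbation then has $L^1$ norm of order $\eps/\kappa$, which is large. Its $L^2$ norm $\delta\simeq\eps/\sqrt\kappa$ is small. The energy method around local Maxwellians \cite{LYY} gives a global solution with total dissipation $O(\delta^2)$.

Let $a_i$ be the characteristic components of this solution. The flux of $a_i$ contains the squares $a_j^2$ of waves with other speeds. These are too large to be treated as errors. We remove them by the cancellation of \cite{CWW}, which goes back to \cite[Lemma~3.4]{LZ} for viscous systems. In \cite{CWW} it is an integration by parts inside a Duhamel integral. Here we use its differential form,
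\[
(\pa_t+\la_i\pa_x)a_j^2=(\la_i-\la_j)\pa_xa_j^2+2a_j(\pa_t+\la_j\pa_x)a_j ,
\]
and absorb $a_j^2$ into the unknown. The off-diagonal viscosity is removed in the same way. Products of waves with different speeds are estimated by an interaction functional of Bony type \cite{Bony}. We arrive at kinetic Burgers waves $b_i\approx a_i$ that solve
\[
(\pa_t+\la_i\pa_x)b_i+\beta_i\pa_x(b_i^2)=A_i\pa_x^2b_i+\pa_xR_i+S_i,\qquad
\|R_i\|_{L^2_{t,x}}=o(\delta),\quad\|S_i\|_{L^1_{t,x}}\lesssim\delta^2 .
\]

The point is that $R_i$ is small relative to the dissipation, rather than relative to a pointwise wave profile. Such an error is absorbed by the viscous term in every convex entropy inequality, however large the Reynolds number is. This is the principle behind the scalar estimates of \cite{Schonbek,BP}. A regularized $L^1$ contraction then completes the proof, without locating any shock.

\subsection{Organization of the paper}
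Section~\ref{sec2} contains the facts we need on the collision operator, the Euler flux and the Burgers equation. In Section~\ref{sec3} we construct the kinetic Burgers waves and estimate their remainders. Theorems~\ref{thm1} and~\ref{thm2} are proved in Section~\ref{sec4}. The Appendix treats local existence and a compensating functional.

\section{Preliminaries}\label{sec2}

\subsection{Basic properties of $L$ and $\Gamma$}
We use the following classical facts \cite{Grad}. The operator $L=-\nu+\mathcal K$ is self-adjoint, $(1+|\xi|)\mathcal K$ is bounded on $L^2_\xi$, and
\begin{equation}\label{coercive}
-\ip{Lg}g\ge\nu_0|\PP_1g|_\nu^2,\qquad\PP_0\Gamma(g,h)=0
\end{equation}
for some $\nu_0>0$. Since $\nu\psi_i=\mathcal K\psi_i-\varphi_i$, it follows that $(1+|\xi|)\psi_i\in L^2_\xi$. We also need the standard estimate \cite{GPS}
\begin{equation}\label{Gamma}
|\nu^{-1/2}\Gamma(g,h)|\lesssim|g|\,|h|_\nu+|g|_\nu|h| .
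\end{equation}
To see it, pair $\Gamma(g,h)$ with a function $k$ and apply the Cauchy--Schwarz inequality to each of the four terms. One factor is $(\int|\xi-\xi_*|^\gamma q\,\M_*k^2)^{1/2}=|k|_\nu$. After the collisional change of variables, the other is $(\int|\xi-\xi_*|^\gamma q\,g^2h_*^2)^{1/2}$. This is bounded by the right side of \eqref{Gamma}.

\subsection{Local Maxwellians and the Euler flux}
For small $a\in\R^5$, let $\M_a$ be the Maxwellian for which
\[
m(a)=\M^{-1/2}(\M_a-\M)=\sum_ia_iE_i+n(a),\qquad\PP_0n(a)=0 .
\]
The map $n$ is smooth with values in every polynomially weighted $L^2_\xi$ space, and $n(0)=n'(0)=0$. The identity $Q(\M_a,\M_a)=0$ reads
\begin{equation}\label{maxw}
Lm(a)+\Gamma(m(a),m(a))=0 .
\end{equation}
The Euler flux and the entropy are
\[
\mathcal F_i(a)=\ip{\xi_1E_i}{m(a)}=\la_ia_i+\ip{\varphi_i}{n(a)},\qquad
\eta(a)=\int\Big(\M_a\log\frac{\M_a}{\M}-\M_a+\M\Big)d\xi .
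\]
We have $\eta(a)=\frac12|a|^2+O(|a|^3)$. Because $\log(\M_a/\M)$ is a collision invariant, $\nabla\eta\cdot d\mathcal F$ is an exact differential. Its primitive is the integral defining $\eta$, with an additional factor $\xi_1$.

\begin{lemma}\label{lem-flux}
\textup{(i)} $\ip{\varphi_i}{n(a)}=-B_i(a,a)+O(|a|^3)$.

\textup{(ii)} $A_i>0$, and $A_{ij}=0$ if $i\ne j$ and $\la_i=\la_j$.

\textup{(iii)} $B_i^{kl}=0$ if $\la_i=\la_k=\la_l=0$. Moreover $\beta_3=-\beta_1=\sqrt2/3$.
\end{lemma}

\begin{proof}
By \eqref{maxw}, $\ip{\varphi_i}{n(a)}=\ip{\psi_i}{Lm(a)}=-\ip{\psi_i}{\Gamma(m(a),m(a))}$. This gives (i).

We have $\PP_1\xi_1\chi_0=0$, while the four functions $\PP_1\xi_1\chi_j$, $1\le j\le4$, are linearly independent. Hence $\varphi_i\neq0$ and $A_i>0$. The operator $L$ commutes with the reflections in $\xi_2$ and in $\xi_3$. Under these, $\varphi_2,\varphi_4,\varphi_5$ have different parities. This proves (ii).

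Maxwellians with zero longitudinal velocity and unit pressure have the same fluxes as $\M$. So $\mathcal F$ vanishes on a three-dimensional manifold through $0$, whose tangent space must be $\ker\Lambda$. Take a curve $a=sv+O(s^2)$ in this manifold. If $\la_i=0$, then (i) gives $B_i(v,v)=0$ for all $v\in\ker\Lambda$. Polarization gives the first claim in (iii).

Finally, let $a_3=s$ and let the other components vanish. By (i), the largest eigenvalue of $\mathcal F'(a)$ is $\la_3+2\beta_3s+O(s^2)$. It also equals the longitudinal velocity plus $\sqrt{5\Theta/3}$, where $\Theta$ is the temperature. To first order, the velocity is $s/\sqrt2$ and $\Theta=1+s\sqrt{2/15}$. Hence $2\beta_3=2\sqrt2/3$. The computation for $\beta_1$ is symmetric.
\end{proof}

\subsection{Review of the Burgers equation}
Let $\beta\ne0$ and $\mu\ge0$. Denote by $\mathbb S^\mu_\tau$ the solution operator of $w_\tau+\beta(w^2)_y=\mu w_{yy}$ on $L^1\cap L^\infty$, taking the entropy solution when $\mu=0$. It is an $L^1$ contraction. It does not increase the $L^1$ norm, the $L^\infty$ norm or the total variation. It satisfies the estimates of Oleinik and Kuznetsov,
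\begin{equation}\label{OK}
2\beta\,\pa_y\mathbb S^\mu_\tau w\le\frac1\tau,\qquad
\|\mathbb S^\mu_\tau w-\mathbb S^0_\tau w\|_{L^1}\le C\sqrt{\mu\tau}\,\operatorname{TV}(w);
\end{equation}
see \cite{Dafermos,Kuznetsov}. By the first estimate, if $|\mathbb S_\tau^\mu w|$ takes the value $H$, its graph lies above a triangle of area $|\beta|\tau H^2$. Therefore $\|\mathbb S^\mu_\tau w\|_{L^\infty}^2\le\|w\|_{L^1}/(|\beta|\tau)$, and
\begin{equation}\label{decay}
\|\mathbb S^\mu_\tau w\|^2\le\|w\|_{L^1}^{3/2}(|\beta|\tau)^{-1/2}\qquad\text{for all }\mu\ge0 .
\end{equation}
For $i=1,3$, let $\bar u_i^\ell$ be the convolution of $\bar u_i$ with a standard mollifier supported in $[-\ell,\ell]$. Then
\begin{equation}\label{moll}
|\bar u_i^\ell|\le K,\qquad\|\bar u_i^\ell-\bar u_i\|_{L^1}\le\Omega(\ell),\qquad\operatorname{TV}(\bar u_i^\ell)\lesssim\Omega(\ell)/\ell .
\end{equation}

\section{Leading waves and remainder in kinetic variables}\label{sec3}

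In this section $t$ and $x$ are measured in mean free times and paths. We study
\begin{equation}\label{f-eq}
f_t+\xi_1f_x=Lf+\Gamma(f,f),\qquad f(0)=f_0,
\end{equation}
and set
\[
\delta=\|f_0\|_{H^2},\qquad\delta_1=\|\pa_xf_0\|_{H^1}.
\]
No $L^1$ bound on $f_0$ is assumed. We decompose
\[
a_i=\ip f{E_i},\qquad f=m(a)+h .
\]
Thus $\PP_0h=0$ and $\PP_1f=n(a)+h$. The two dissipation rates are
\[
\D=\|h\|_\nu^2+\|f_x\|_\nu^2+\|f_{xx}\|_\nu^2,\qquad
\D_1=\|\PP_1f_x\|_\nu^2+\|f_{xx}\|_\nu^2 .
\]

\subsection{Energy estimates}
The method of this subsection is that of \cite{LYY,Kaw90}. We include the proof because we need the improved bound \eqref{en2}.

\begin{proposition}\label{prop-energy}
If $\delta$ is sufficiently small, \eqref{f-eq} has a global solution $f\in C([0,\infty);H^2)$, and
\begin{align}
\sup_t\|f\|_{H^2}^2+\int_0^\infty\D\,dt&\lesssim\delta^2,\label{en1}\\
\sup_t\|f_x\|_{H^1}^2+\int_0^\infty\D_1\,dt&\lesssim\delta_1^2+\delta^4,\label{en2}\\
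\|\PP_1f(t)\|&\lesssim\delta e^{-ct}+\delta_1+\delta^2 .\label{en3}
\end{align}
It is unique among solutions for which the left side of \eqref{en1} is small.
\end{proposition}

\begin{proof}
By the local theory in Subsection~\ref{app-local}, it suffices to prove the estimates while $\N=\|f\|_{H^2}$ is small. The energy identities below are justified by mollification in $x$ and truncation in $\xi$. Sobolev's inequality and the conservation laws give
\[
\sup_x\big(|a|+|h|+|f_x|\big)\lesssim\N,\qquad\sup_x|h|_\nu\lesssim\D^{1/2},\qquad|a_t|\lesssim|f_x| .
\]

\emph{Step 1: derivatives.} We have $\pa_x\Gamma(f,f)=2\Gamma(f,f_x)$ and $\pa_x^2\Gamma(f,f)=2\Gamma(f,f_{xx})+2\Gamma(f_x,f_x)$. Since $|f|_\nu\lesssim|a|+|h|_\nu$, \eqref{Gamma} gives
\[
\|\nu^{-1/2}\pa_x^k\Gamma(f,f)\|\lesssim\N\D^{1/2},\qquad k=1,2 .
\]
By \eqref{coercive},
\[
\frac d{dt}\|\pa_x^kf\|^2+\nu_0\|\PP_1\pa_x^kf\|_\nu^2\lesssim\N^2\D,\qquad k=1,2 .
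\]
The pair $(a_x,\PP_1f_x)$ solves system \eqref{linsys} of the Appendix with $r_1=0$ and $r_2=\pa_x\Gamma(f,f)$. Let $I$ be the functional of Lemma~\ref{lem-comp}. For a small $c_1>0$, the quantity $\mathcal E_1=\|f_x\|^2+\|f_{xx}\|^2+c_1I[a_x,\PP_1f_x]$ satisfies
\begin{equation}\label{E1}
\mathcal E_1\simeq\|f_x\|_{H^1}^2,\qquad\frac{d\mathcal E_1}{dt}+c\D_1\lesssim\N^2\D .
\end{equation}

\emph{Step 2: the undifferentiated solution.} By \eqref{maxw}, the pair $(a,h)$ solves \eqref{linsys} with
\[
r_1=-\pa_x\ip\varphi{n(a)},\qquad r_2=\Gamma(2m(a)+h,h)-\pa_tn(a)-\PP_1\xi_1\pa_xn(a).
\]
These terms satisfy $\|r_1\|+\|\nu^{-1/2}r_2\|\lesssim\N(\|h\|_\nu+\|f_x\|)$. The equation for $h$ gives
\begin{equation}\label{h-en}
\frac12\frac d{dt}\|h\|^2+\nu_0\|h\|_\nu^2\le-\int a_x\cdot\ip\varphi h\,dx+C\N\big(\|h\|_\nu+\|f_x\|\big)\|h\|_\nu .
\end{equation}
The equation for $a$ is $a_t+\pa_x(\mathcal F(a)+\ip\varphi h)=0$. Multiplying it by $\nabla\eta(a)$, we get
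\[
\frac d{dt}\int\eta(a)\,dx=\int\pa_x\nabla\eta(a)\cdot\ip\varphi h\,dx=\int a_x\cdot\ip\varphi h\,dx+O(\N\D).
\]
The two integrals of $a_x\cdot\ip\varphi h$ cancel on addition. Moreover $\|h_x\|^2\lesssim\D_1+\N^2\D$. For a small $c_2>0$, Lemma~\ref{lem-comp} and \eqref{E1} therefore show that
\[
\mathcal E=\int\eta(a)\,dx+\frac12\|h\|^2+\mathcal E_1+c_2I[a,h]\simeq\N^2,\qquad\frac{d\mathcal E}{dt}+c\D\lesssim\N\D .
\]
This proves \eqref{en1} and global existence. Integrating \eqref{E1} then gives \eqref{en2}.

\emph{Step 3: the initial layer.} By \eqref{h-en} and \eqref{en2},
\[
\frac d{dt}\|h\|^2+c\|h\|^2\lesssim\|f_x\|^2\lesssim\delta_1^2+\delta^4 .
\]
Together with $\|n(a)\|\lesssim\delta^2$, this gives \eqref{en3}.
\end{proof}

The inequality $\|a\|_{L^\infty}^2\lesssim\|a\|\|a_x\|$ implies $\int|a|^6dx\lesssim\|a\|^4\|a_x\|^2$. Hence
\begin{equation}\label{cubic}
\big\||a|^3\big\|_{L^2_{t,x}}\lesssim\delta^3,\qquad
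\big\|(|f|+|f_x|)(|h|_\nu+|f_x|)\big\|_{L^2_{t,x}}\lesssim\delta^2 .
\end{equation}
Cubic terms in a flux are therefore harmless. The quadratic terms need the structure described next.

\subsection{Interaction of waves with different speeds}
Write $X_i=\pa_t+\la_i\pa_x$ and $\pi_i=\ip{\varphi_i}f=\ip{\varphi_i}{\PP_1f}$. The conservation laws and Lemma~\ref{lem-flux}(i) give
\begin{equation}\label{cons}
X_ia_i=-\pa_x\pi_i,\qquad\pi_i=-B_i(a,a)+\tilde\pi_i,\qquad|\tilde\pi_i|\lesssim|a|^3+|h| .
\end{equation}
Products of waves with different speeds are measured by
\[
W=\sum_{\la_p\ne\la_q}|a_pa_q| .
\]

\begin{lemma}\label{lem-cubic}
If $\la_k=\la_l$, then $a_k\pa_x\pi_l=\pa_xG_{kl}+S_{kl}$, where
\[
|G_{kl}|\lesssim|a_k|\big(|a|^2+|h|\big),\qquad|S_{kl}|\lesssim|a_x|\big(|a|^3+|h|+W\big).
\]
\end{lemma}

\begin{proof}
The term $a_k\pa_x\tilde\pi_l=\pa_x(a_k\tilde\pi_l)-\tilde\pi_l\pa_xa_k$ has the required form. It remains to treat $a_k\pa_x(a_pa_q)$ when $B_l^{pq}\ne0$. There are three cases.
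\begin{itemize}
\item If $\la_p\ne\la_q$, this term equals $\pa_x(a_ka_pa_q)-a_pa_q\pa_xa_k$.
\item If $\la_p=\la_q\ne\la_k$, it is $O(|a_x|W)$ by the product rule.
\item If $\la_p=\la_q=\la_k=\la_l$, this common speed is nonzero by Lemma~\ref{lem-flux}(iii). It is thus a simple eigenvalue. So $p=q=k$, and the term is $\frac23\pa_xa_k^3$.\qedhere
\end{itemize}
\end{proof}

\begin{lemma}[Transversal estimate]\label{lem-bilinear}
We have
\[
\|W\|_{L^2_{t,x}}+\|G_{kl}\|_{L^2_{t,x}}+\|S_{kl}\|_{L^1_{t,x}}\lesssim\delta^2 .
\]
\end{lemma}

\begin{proof}
The bound for $G_{kl}$ follows from \eqref{cubic}. Fix $T<\infty$, and let $J$ be the norm of $W$ in $L^2((0,T)\times\R)$. It is finite by \eqref{en1}. By \eqref{en1} and \eqref{cubic},
\begin{equation}\label{SJ}
\int_0^T\!\!\int|S_{kl}|\,dx\,dt\lesssim\delta(\delta+J).
\end{equation}
By \eqref{cons} and Lemma~\ref{lem-cubic},
\[
\pa_ta_j^2+\pa_x\big(\la_ja_j^2+2G_{jj}\big)=-2S_{jj}.
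\]
For $\la_j<\la_k$, set
\[
P(t)=\iint_{x<y}a_j^2(t,x)a_k^2(t,y)\,dx\,dy .
\]
Then $0\le P\lesssim\delta^4$, and
\[
P'=(\la_k-\la_j)\int a_j^2a_k^2\,dx+2\int\big(G_{kk}a_j^2-G_{jj}a_k^2\big)dx+O(\delta^2)\int\big(|S_{jj}|+|S_{kk}|\big)dx .
\]
The second integrand is $O\big(W|a|(|a|^2+|h|)\big)$. Its integral over $(0,T)\times\R$ is $O(\delta^2J)$ by \eqref{cubic}. Integrating in time and summing over $j,k$, we find
\[
J^2\lesssim\delta^4+\delta^2J+\delta^3(\delta+J).
\]
Thus $J\lesssim\delta^2$ uniformly in $T$. The bound for $S_{kl}$ now follows from \eqref{SJ}.
\end{proof}

\subsection{Leading waves and remainder structure}
We define the kinetic Burgers waves by
\begin{equation}\label{b-def}
b_i=a_i+\pa_x\ip{\psi_i}f+\sum_{j:\,\la_j\ne\la_i}\frac{A_{ij}}{\la_j-\la_i}\,\pa_xa_j
+\sum_{k,l:\,\la_k=\la_l\ne\la_i}\frac{B_i^{kl}}{\la_k-\la_i}\,a_ka_l .
\end{equation}

\begin{proposition}[Remainder structure]\label{prop-b}
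The function $b_i\in C([0,\infty);H^1(\R))$ solves
\begin{equation}\label{b-eq}
X_ib_i+\beta_i\pa_x(b_i^2)=A_i\pa_x^2b_i+\pa_xR_i+S_i,
\end{equation}
and
\begin{equation}\label{b-est}
\|R_i\|_{L^2_{t,x}}+\sup_t\|b_i-a_i\|\lesssim\delta_1+\delta^2,\qquad
\|S_i\|_{L^1_{t,x}}\lesssim\delta^2,\qquad\|b_i\|_{L^\infty_{t,x}}\lesssim\delta .
\end{equation}
\end{proposition}

\begin{proof}
Since $\pi_i=\ip{\psi_i}{Lf}$, equation \eqref{f-eq} gives
\[
\pi_i=\pa_t\ip{\psi_i}f+\pa_x\ip{\xi_1\psi_i}f-\ip{\psi_i}{\Gamma(f,f)}.
\]
We insert $f=\PP_0f+\PP_1f$. Using $\ip{\xi_1\psi_i}{E_j}=-A_{ij}$ and $\PP_0\psi_i=0$, we obtain the exact identity
\[
\pi_i=X_i\ip{\psi_i}f-\sum_jA_{ij}\pa_xa_j-B_i(a,a)+\rho_i,
\]
where
\[
\rho_i=\ip{(\xi_1-\la_i)\psi_i}{\PP_1f_x}-\ip{\psi_i}{\Gamma(\PP_1f,\,2\PP_0f+\PP_1f)} .
\]
By \eqref{Gamma} and $\PP_1f=n(a)+h$, we have $|\rho_i|\lesssim|\PP_1f_x|+|a|^3+|f||h|_\nu$. Substitution into \eqref{cons} yields
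\begin{equation}\label{NSform}
X_i\big(a_i+\pa_x\ip{\psi_i}f\big)=\pa_x\Big(\sum_jA_{ij}\pa_xa_j+B_i(a,a)-\rho_i\Big).
\end{equation}

We now apply the cancellation. For $\la_j\ne\la_i$ and $\la_k=\la_l\ne\la_i$, \eqref{cons} and Lemma~\ref{lem-cubic} give
\begin{align*}
X_i\pa_xa_j&=(\la_i-\la_j)\pa_x^2a_j-\pa_x^2\pi_j,\\
X_i(a_ka_l)&=(\la_i-\la_k)\pa_x(a_ka_l)-\pa_x(G_{kl}+G_{lk})-(S_{kl}+S_{lk}).
\end{align*}
With the coefficients in \eqref{b-def}, the first terms on the right cancel the corresponding terms of \eqref{NSform}. By Lemma~\ref{lem-flux}(ii),(iii), the only surviving terms built from the speed $\la_i$ alone are $A_i\pa_xa_i$ and $-\beta_ia_i^2$. Hence \eqref{b-eq} holds with
\begin{align*}
S_i&=-2\sum_{\la_k=\la_l\ne\la_i}\frac{B_i^{kl}}{\la_k-\la_i}S_{kl},\\
R_i&=\sum_{\la_k\ne\la_l}B_i^{kl}a_ka_l-\rho_i-\sum_{\la_j\ne\la_i}\frac{A_{ij}}{\la_j-\la_i}\pa_x\pi_j
-2\sum_{\la_k=\la_l\ne\la_i}\frac{B_i^{kl}}{\la_k-\la_i}G_{kl}\\
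&\quad-A_i\pa_x(b_i-a_i)+\beta_i(b_i^2-a_i^2).
\end{align*}
From \eqref{b-def} we read off
\[
|b_i-a_i|\lesssim|f_x|+|a|^2,\qquad|\pa_x(b_i-a_i)|\lesssim|f_{xx}|+|a||a_x| .
\]
Also $|\pa_x\pi_j|\lesssim|\PP_1f_x|$. Therefore
\[
|R_i|\lesssim W+|a|^3+|\PP_1f_x|+|f_{xx}|+(|f|+|f_x|)(|h|_\nu+|f_x|).
\]
Now \eqref{b-est} follows from \eqref{en1}, \eqref{en2}, \eqref{cubic} and Lemma~\ref{lem-bilinear}.
\end{proof}

Lemma~\ref{lem-cubic} also shows that $S_i\in L^\infty_tL^2_x$. Thus $\pa_tb_i\in L^2_{\rm loc}(H^{-1})$, and the chain rule applies to the integrals of convex functions used below.

\section{Fluid approximation to the Burgers equation}\label{sec4}

\subsection{Passage to the acoustic variables}
We return to the macroscopic variables $(t,x)$ and assume \eqref{data} with $\omega\le1$. Constants may now depend on $K$. The function $f(T,X)=\eps g(\kappa T,\kappa X)$ solves \eqref{f-eq}, and
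\[
\|\pa_X^kf_0\|=\frac\eps{\sqrt\kappa}\,\kappa^k\|\pa_x^kg_0\|,\qquad k=0,1,2 .
\]
Consequently
\begin{equation}\label{scale}
\delta\lesssim\frac\eps{\sqrt\kappa}\le\omega,\qquad\delta_1+\delta^2\lesssim\frac\eps{\sqrt\kappa}\,\omega .
\end{equation}
For $\omega\le\omega_0$, Section~\ref{sec3} applies. It gives the global solution, and \eqref{en3} becomes \eqref{main1b}.

Fix $i$, and put
\[
\tau=\eps t,\qquad y=x-\la_it,\qquad\mu=A_i\kappa/\eps,\qquad\beta=\beta_i .
\]
In the variables $(\tau,y)$, the functions $v=b_i/\eps$, $r=R_i/\eps^2$ and $s=S_i/(\kappa\eps^2)$ satisfy
\begin{equation}\label{v-eq}
v_\tau+\beta(v^2)_y=\mu v_{yy}+r_y+s .
\end{equation}
The function $\theta=\theta_i$ of \eqref{viscous} solves the same equation with $r=s=0$ and data $\bar u=\bar u_i$. Since $d\tau\,dy=\eps\kappa^2\,dT\,dX$, \eqref{b-est} and \eqref{scale} give
\begin{equation}\label{rs}
\frac1\mu\|r\|_{L^2_{\tau,y}}^2=\frac{\kappa}{A_i\eps^2}\|R_i\|_{L^2_{T,X}}^2\lesssim\omega^2,\qquad
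\|s\|_{L^1_{\tau,y}}=\frac\kappa\eps\|S_i\|_{L^1_{T,X}}\lesssim\eps .
\end{equation}
We also have $\|v\|_{L^\infty}\lesssim\delta/\eps$ and $\eps\le\omega$. Hence
\begin{equation}\label{sv}
\|s\|_{L^1_{\tau,y}}\big(1+\|v\|_{L^\infty}\big)\lesssim\omega,\qquad
\sup_\tau\|v-\ip g{E_i}\|\lesssim\omega,\qquad\|v(0)-\bar u\|\lesssim\omega .
\end{equation}
The Reynolds number enters these bounds only through the quotient $\|r\|^2/\mu$.

\subsection{Rigorous estimates}

\begin{lemma}\label{lem-amp}
For $0\le\tau'\le\tau$,
\begin{equation}\label{amp}
\|v(\tau)\|^2\le\|v(\tau')\|^2+C\omega,\qquad\big\|(|v(\tau)|-K)_+\big\|^2\lesssim\omega .
\end{equation}
If $\beta=0$, then $\|v(\tau)-\theta(\tau)\|^2\lesssim\omega$.
\end{lemma}

\begin{proof}
Let $H(v)=v^2$ or $H(v)=(|v|-K)_+^2$. In both cases $0\le H''\le2$ and $|H'(v)|\le2|v|$. The convection term integrates to zero, so
\[
\frac d{d\tau}\int H(v)\,dy=-\int H''(v)\big(\mu v_y^2+v_yr\big)dy+\int H'(v)s\,dy
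\le\frac{\|r\|^2}{2\mu}+2\|v\|_{L^\infty}\|s\|_{L^1_y}.
\]
By \eqref{rs} and \eqref{sv}, the time integral of the right side is $O(\omega)$. Since $|\bar u|\le K$, we also have $\|(|v(0)|-K)_+\|\le\|v(0)-\bar u\|$. This proves \eqref{amp}.

If $\beta=0$, then $v-\theta$ itself solves \eqref{v-eq}, and $|\theta|\le K$. The same computation with $H(z)=z^2$ gives the last claim.
\end{proof}

\begin{proposition}[Comparison across shocks]\label{prop-compare}
If $\beta\ne0$, then for every $\tau\ge0$,
\begin{equation}\label{compare}
\|v(\tau)-\theta(\tau)\|^2\lesssim\Omega\big(\omega(1+\tau)^{1/2}\big).
\end{equation}
\end{proposition}

\begin{proof}
Fix the final time $\tau$, and choose the constants
\[
\ell=\omega(1+\tau)^{1/2},\qquad\alpha=\omega(1+\tau)^{-1/2}.
\]
Let $\tilde\theta$ be the viscous solution with the mollified data $\bar u^\ell$ of \eqref{moll}. Then $z=v-\tilde\theta$ satisfies
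\[
z_\tau+\beta(z^2+2\tilde\theta z)_y=\mu z_{yy}+r_y+s .
\]
Set $H_\alpha(z)=\sqrt{\alpha^2+z^2}-\alpha$ and $\Phi=zH_\alpha'-H_\alpha$. Direct calculation gives
\[
|H_\alpha'|\le1,\qquad0<H_\alpha''\le\frac1\alpha,\qquad H_\alpha\le\frac{z^2}{2\alpha},\qquad
0\le\Phi=\alpha-\frac{\alpha^2}{\sqrt{\alpha^2+z^2}}\le\alpha .
\]
We multiply the equation by $H_\alpha'(z)$ and integrate. The term $(z^2)_y$ contributes zero. Since $\Phi'=zH_\alpha''$, the other convection term is
\[
-2\beta\int H_\alpha'(z)(\tilde\theta z)_y\,dy=2\beta\int\tilde\theta\,\pa_y\Phi(z)\,dy=-2\beta\int\tilde\theta_y\Phi(z)\,dy .
\]
The remainder $r$ is absorbed by the viscosity:
\[
-\int H_\alpha''(z)\big(\mu z_y^2+z_yr\big)dy\le\frac{\|r\|^2}{4\alpha\mu}.
\]
Thus
\[
\frac d{d\tau}\int H_\alpha(z)\,dy\le2|\beta|\alpha\operatorname{TV}(\bar u^\ell)+\frac{\|r\|^2}{4\alpha\mu}+\|s\|_{L^1_y}.
\]
At time zero,
\[
\int H_\alpha(z)\,dy\le\frac{\|v(0)-\bar u\|^2}{2\alpha}+\|\bar u-\bar u^\ell\|_{L^1}.
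\]
The $L^1$ contraction gives $\|\tilde\theta-\theta\|_{L^1}\le\Omega(\ell)$. Combining these bounds with \eqref{moll}, \eqref{rs} and \eqref{sv}, we obtain at the final time
\begin{equation}\label{Halpha}
\int H_\alpha(v-\theta)\,dy\lesssim\Omega(\ell)\Big(1+\frac{\alpha\tau}\ell\Big)+\frac{\omega^2}\alpha+\omega\lesssim\Omega(\ell).
\end{equation}
The last step uses $\alpha\tau\le\ell$ and $\omega\le\omega^2/\alpha=\ell$.

It remains to pass to the $L^2$ norm. Let $Z=v-\theta$, and recall that $|\theta|\le K$ and $\alpha\le1$. Where $|v|\le2K$,
\[
Z^2=\big(\sqrt{\alpha^2+Z^2}+\alpha\big)H_\alpha(Z)\le(3K+2)H_\alpha(Z).
\]
Where $|v|>2K$, we have $|Z|\le3(|v|-K)$. Therefore \eqref{Halpha} and \eqref{amp} imply \eqref{compare}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Global existence and \eqref{main1b} were obtained above. By \eqref{sv}, it suffices to estimate $\|v-\theta\|^2$ for each $i$. For $i=2,4,5$, the required bound is in Lemma~\ref{lem-amp}.

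Let $i=1,3$ and $\tau_*=1/\omega$. For $\tau\le\tau_*$, we use \eqref{compare} and the subadditivity of $\Omega$. For $\tau\ge\tau_*$, the estimates \eqref{amp}, \eqref{compare} and \eqref{decay} give
\[
\|v(\tau)\|^2\le2\|\theta(\tau_*)\|^2+2\|(v-\theta)(\tau_*)\|^2+C\omega\lesssim\Omega(\omega^{1/2}).
\]
In the same range, $\|\theta(\tau)\|^2\lesssim\omega^{1/2}$ by \eqref{decay}. This proves \eqref{main1}.
\end{proof}

\subsection{Comparison with the inviscid equation}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Let $i=1,3$ and $\tau>0$. We apply the second estimate of \eqref{OK} to $\bar u_i^\ell$ with $\ell=\sqrt{\mu\tau}$. By \eqref{moll} and the $L^1$ contraction,
\[
\|\mathbb S^\mu_\tau\bar u_i-\mathbb S^0_\tau\bar u_i\|^2\le2K\|\mathbb S^\mu_\tau\bar u_i-\mathbb S^0_\tau\bar u_i\|_{L^1}\lesssim\Omega(\sqrt{\mu\tau}).
\]
For $\tau\le\mu^{-1/2}$, the right side is at most $\Omega(\mu^{1/4})$. For $\tau\ge\mu^{-1/2}$, \eqref{decay} bounds the left side by $C\mu^{1/4}$. Since $\mu=A_i\kappa/\eps$, this and \eqref{main1} prove \eqref{main2}.

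Finally, suppose that $\omega\to0$, $\kappa/\eps\to0$ and $\tau_0\le\eps t\le\tau_1$. Then $\kappa t\to0$ uniformly, so $e^{\kappa A_it\pa_x^2}\bar u_i\to\bar u_i$ in $L^2$. Also $t/\kappa\ge\tau_0/(\eps\kappa)\to\infty$, so $\PP_1g\to0$ by \eqref{main1b}. This proves \eqref{main2b}.
\end{proof}

\section{Appendix}

\subsection{Local existence}\label{app-local}
On the time interval $[0,1]$, put
\[
Y(f)=\sup_t\|f\|_{H^2}+\|\nu^{1/2}f\|_{L^2_tH^2}.
\]
By \eqref{coercive}, the solution of $f_t+\xi_1f_x-Lf=G$ satisfies
\[
Y(f)\lesssim\|f(0)\|_{H^2}+\|\nu^{-1/2}G\|_{L^2_tH^2}.
\]
By \eqref{Gamma}, the Leibniz rule and Sobolev's inequality,
\[
\|\nu^{-1/2}\Gamma(f,\tilde f)\|_{L^2_tH^2}\lesssim Y(f)Y(\tilde f).
\]
For small data, the contraction principle gives a unique small solution of \eqref{f-eq} on $[0,1]$, with $Y(f)\lesssim\|f(0)\|_{H^2}$. The a priori bound \eqref{en1} allows this step to be repeated indefinitely.

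\subsection{A compensating functional}
The next lemma is a version of Kawashima's construction \cite{Kaw90}.

\begin{lemma}\label{lem-comp}
Let $\bar a(t,x)\in\R^5$ and $k(t,x,\cdot)\in\operatorname{Ran}\PP_1$ solve
\begin{equation}\label{linsys}
\bar a_t+\Lambda\bar a_x+\ip\varphi{k_x}=r_1,\qquad
k_t+\PP_1\xi_1k_x+\sum_i\varphi_i\pa_x\bar a_i=Lk+r_2 .
\end{equation}
Put $N=\|k\|_\nu+\|k_x\|+\|r_1\|+\|\nu^{-1/2}r_2\|$. There is a quadratic functional $I=I[\bar a,k]$ such that
\[
|I|\lesssim\|\bar a_x\|\big(\|\bar a\|+\|k\|\big),\qquad\frac{dI}{dt}+c\|\bar a_x\|^2\lesssim N^2 .
\]
\end{lemma}

\begin{proof}
Write $\sum\bar a_iE_i=\sum_{j=0}^4w_j\chi_j$ and $w'=(w_1,\dots,w_4)$. The linear independence noted in the proof of Lemma~\ref{lem-flux} gives $\|\sum\varphi_i\pa_x\bar a_i\|\gtrsim\|w'_x\|$. Using both equations and one integration by parts,
\[
\frac d{dt}\int\bar a_x\cdot\ip\varphi k\,dx
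=\int\big(\bar a_x\cdot\ip\varphi{k_t}-\bar a_t\cdot\ip\varphi{k_x}\big)dx
\le-c\|w'_x\|^2+CN\big(\|\bar a_x\|+N\big).
\]
The first equation of \eqref{linsys} shows that $\pa_tw_0+\pa_xw_1$ and $\pa_tw_1+\pa_x(w_0+\sqrt{2/3}\,w_4)$ are $O(N)$ in $L^2_x$. Hence
\[
\frac d{dt}\int w_1\pa_xw_0\,dx\le-\frac12\|\pa_xw_0\|^2+C\|w'_x\|^2+CN^2 .
\]
We take $I=\int\big(\bar a_x\cdot\ip\varphi k+c_0w_1\pa_xw_0\big)dx$ with $c_0>0$ small, and conclude by Young's inequality.
\end{proof}

\end{document}
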